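\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
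\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\def\st{\stackrel{\text{def}}{=}}

\title[Homomorphisms between scalar generalized Verma modules]{Knapp-Stein conjugation and homomorphisms between scalar generalized Verma modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the homomorphisms between scalar generalized Verma modules for all complex semisimple Lie algebras, all parabolic subalgebras and all parameters. Equivalently, we classify the invariant differential operators between line bundles on flag manifolds. Each homomorphism is a composition of elementary ones, as conjectured by Matumoto. The proof rests on the fact that, outside an explicit set of parameters, Knapp-Stein conjugation takes differential operators to differential operators.
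\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The conformal powers of the Laplacian, the CR invariant powers of the sub-Laplacian and the powers of Cayley's determinant operator are objects of the same kind. Each of them acts between two homogeneous line bundles over a flag manifold $G/P$ and commutes with $G$. By duality, such an operator is a homomorphism between two {\it scalar generalized Verma modules}
\begin{align}\label{eq:Verma}
  M_\p(\lambda)\st U(\g)\otimes_{U(\p)}\C_{\lambda-\rho_\n}.
\end{align}
Here $\p=\fl\oplus\n$ is a parabolic subalgebra of the complex semisimple Lie algebra $\g$, $\lambda$ is a character of $\fl$, and $\rho_\n$ is half the sum of the roots of $\n$. For a Borel subalgebra, the theorem of Verma \cite{V} and Bernstein-Gelfand-Gelfand \cite{BGG} describes all homomorphisms in terms of chains of reflections.

The corresponding problem for a general parabolic subalgebra goes back to Lepowsky. He showed that the homomorphisms are injective and unique up to a scalar, and constructed families of them \cite{L1,L2}. The Hermitian symmetric case was settled by Boe \cite{Boe}. Matumoto \cite{M1} then treated all maximal parabolic subalgebras, case by case. He also showed that a homomorphism for a maximal parabolic subalgebra of a Levi subalgebra of $\g$ gives rise to one for $\g$. These are the {\it elementary homomorphisms}, and he conjectured that every non-zero homomorphism between scalar generalized Verma modules is a composition of them, see \cite{M2}. He proved this for a class of parabolic subalgebras at regular infinitesimal character \cite{M2}, and for $\mathfrak{gl}(n,\C)$ \cite{M3}. To our knowledge the general case has remained open.

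In this paper we prove Matumoto's conjecture, with no restriction on $\g$, on $\p$ or on the infinitesimal character. The result takes the following form. Every restricted root $\alpha$ of $(\g,\fl)$ determines a Levi subalgebra $\m_\alpha$ of $\g$ and a maximal parabolic subalgebra of $\m_\alpha$. The nilradical of the latter carries at most one irreducible semi-invariant polynomial. If there is one, we write $-\beta_\alpha$ for its weight. The $\beta_\alpha$ turn out to form a root system $R$, in which $\p$ selects a positive system $R_\p^+$. We show that $\Hom_\g(M_\p(\mu),M_\p(\lambda))\neq0$ if and only if there is a chain $\lambda=\lambda_0,\lambda_1,\dots,\lambda_r=\mu$, $r\geq 0$, such that
\begin{align}\label{eq:chain}
  \lambda_j=\lambda_{j-1}-m_j\beta_j,\qquad \beta_j\in R_\p^+,\qquad
  m_j=\langle\lambda_{j-1},\beta_j^\vee\rangle\in\N=\{1,2,\dots\}.
\end{align}
In other words, the Bernstein-Gelfand-Gelfand criterion holds for every parabolic subalgebra, once the root system of $\g$ is replaced by $R$.

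The method comes from the construction of Bernstein-Sato operators by Clerc \cite{C} and by Fischmann, {\O}rsted and Somberg \cite{FOS}. For the conformal group, they conjugate the multiplication by a coordinate function with Knapp-Stein operators and find that the result
\begin{align}\label{eq:FOS}
  I_{\lambda+1}\circ x_n\circ I_{n-\lambda}
\end{align}
is a differential operator, although two of its factors are non-local. We apply this conjugation, in an algebraic form, to all differential operators between two line bundles, and we determine the parameters at which it may fail to give a differential operator. Away from these parameters, an invariant operator can be transported from $\p$ to an adjacent parabolic subalgebra. At these parameters it splits off an elementary factor. An induction then gives \eqref{eq:chain}. Conjugation by intertwining operators also underlies the study of differential operators on $G/[P,P]$, see \cite{BBP} for Borel subgroups and \cite{Hsu} for maximal parabolic subgroups. Other borrowed ideas are credited where they occur.

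The paper is organized in three further sections. Section \ref{Prelim} contains the notation and standard facts on generalized Verma modules, restricted roots and differential operators on the big cell.

Section \ref{Conj} deals with a maximal parabolic subalgebra. We construct the conjugation in Theorem \ref{Conjugation}, use it to produce invariant operators in Theorem \ref{Existence}, and determine the exceptional parameters in Theorem \ref{Exceptional}. No case-by-case analysis is involved.

In Section \ref{Appl} we pass to arbitrary parabolic subalgebras and prove the classification, Theorem \ref{Main}. We close with examples and with the corresponding statement for real flag manifolds.

\section{Preliminaries}\label{Prelim}

Let $G$ be a connected, simply connected complex semisimple group with Lie algebra $\g$. We fix a Cartan subalgebra $\h$ and a Levi subalgebra $\fl\supset\h$ with center $\fa$. The Killing form induces a form $(\cdot,\cdot)$ on $\h^*$, and $\langle\lambda,\beta^\vee\rangle\st2(\lambda,\beta)/(\beta,\beta)$. We regard $\fa^*\subset\h^*$ as the space of characters of $\fl$. We fix a positive system for $\fl$, with half sum $\rho_\fl$. All parabolic subalgebras denoted by $\p$, $\p'$, etc.\ have Levi factor $\fl$, unless stated otherwise. The dimension of a module means its Gelfand-Kirillov dimension.

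\subsection{Scalar generalized Verma modules}
Let $\p=\fl\oplus\n$, with group $P$ and opposite nilradical $\n^-$. The module \eqref{eq:Verma} has infinitesimal character $\lambda+\rho_\fl$ and is free of rank one over $U(\n^-)$. Its Poincar\'e-Birkhoff-Witt filtration is $\p$-stable. Up to the inducing character, the associated graded $\p$-module is $S(\g/\p)=\C[\n]$. The leading term of a vector is called its {\it symbol}.

By Richardson's theorem \cite{R}, there is a nilpotent $G$-orbit $\mathbb{O}$ of dimension $2\dim\n$ such that $\mathbb{O}\cap\n$ is a single, dense $P$-orbit in $\n$. Hence a $P$-semi-invariant polynomial on $\n$ is determined by its weight up to a scalar. In particular, it is homogeneous. The next lemma is well known, cf. \cite{L1}.

\begin{lem}\label{Basic}
\begin{enumerate}
\item A non-zero homomorphism $M_\p(\mu)\to M_\p(\lambda)$ is injective and unique up to a scalar. If it exists, then $\mu-\lambda$ is the weight of a semi-invariant in $\C[\n]$, so $\lambda-\mu$ is a sum of roots of $\n$.
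\item The socle of $M_\p(\lambda)$ is simple of dimension $\dim\n$, and the quotient by it has smaller dimension.
\end{enumerate}
\end{lem}
\begin{proof}
A homomorphism is the right multiplication by an element of the domain $U(\n^-)$, whose symbol is a semi-invariant of weight $\mu-\lambda$. Two homomorphisms have proportional symbols. So a non-trivial linear combination of them has lower degree, and must vanish. For (2), note that two non-zero left ideals of the Noetherian domain $U(\n^-)$ intersect non-trivially, and that the quotient by a non-zero left ideal has dimension less than $\dim\n$.
\end{proof}

\subsection{Restricted roots and semi-invariants}
Project the roots of $\g$ orthogonally to $\fa^*$, and let $\Sigma$ consist of the shortest non-zero projection on each ray. For $\alpha\in\Sigma$ let $\m_\alpha$ be the centralizer of $\ker\alpha\subset\fa$ in $\g$. Let $\n_\alpha$ be the sum of the root spaces belonging to positive multiples of $\alpha$. Then $\p_\alpha\st\fl\oplus\n_\alpha$ is a maximal parabolic subalgebra of $\m_\alpha$, opposite to $\p_{-\alpha}$. We denote by $\omega_\alpha\in\R_{>0}\alpha$ the corresponding fundamental weight of $[\m_\alpha,\m_\alpha]$, and put
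\begin{align*}
  t_\alpha(\lambda)\st\frac{(\lambda,\omega_\alpha)}{(\omega_\alpha,\omega_\alpha)},\qquad
  s_\alpha\lambda\st\lambda-2t_\alpha(\lambda)\omega_\alpha .
\end{align*}
The number $t_\alpha(\lambda)$ is the value of $\lambda$ on the simple coroot of $\m_\alpha$ that does not belong to $\fl$. It is therefore an integer if $\lambda\in\fa^*$ is a sum of roots.

The weight of a non-constant $\p_\alpha$-semi-invariant in $\C[\n_\alpha]$ lies in $-\N\omega_\alpha$, and its irreducible factors are again semi-invariant. Any two such polynomials have powers of equal weight, and these powers are proportional. So there is, up to a scalar, at most one irreducible semi-invariant $f_\alpha$. If it exists, we write its weight as $-\beta_\alpha$, where
\begin{align*}
  \beta_\alpha=k_\alpha\omega_\alpha,\qquad k_\alpha\in\N,\qquad\text{so that}\qquad
  \langle\lambda,\beta_\alpha^\vee\rangle=2t_\alpha(\lambda)/k_\alpha .
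\end{align*}
We define
\begin{align*}
  R\st\{\beta_\alpha:\ \alpha\in\Sigma,\ f_\alpha\text{ exists}\}.
\end{align*}
The Chevalley involution shows that $R=-R$.

The parabolic subalgebras with Levi factor $\fl$ correspond to the chambers of the real hyperplane arrangement defined by $\Sigma$. Put
\begin{align*}
  \Sigma(\p)\st\{\alpha\in\Sigma:\n_\alpha\subset\n\},\qquad R_\p^+\st\{\beta_\alpha\in R:\alpha\in\Sigma(\p)\}.
\end{align*}
We call $\alpha\in\Sigma(\p)$ {\it simple} if it defines a wall of the chamber of $\p$. Every element of $\Sigma(\p)$ is a non-negative combination of simple ones. If $\alpha$ is simple, then $\p=\p_\alpha\oplus\fu$, where $\q=\m_\alpha\oplus\fu$ is a parabolic subalgebra with Levi factor $\m_\alpha$. The parabolic subalgebra {\it adjacent to $\p$ along $\alpha$} is $\p'=\p_{-\alpha}\oplus\fu$. The set $\Sigma(\p')$ arises from $\Sigma(\p)$ by replacing $\alpha$ with $-\alpha$.

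\subsection{Differential operators on the big cell}\label{BigCell}
For $\g$-modules $M,M'$ let $\cF(M,M')$ be the space of linear maps $u:M\to M'$ which generate a finite-dimensional module under $u\mapsto Zu-uZ$, $Z\in\g$. It is a $U(\g)$-bimodule. For a finite-dimensional module $F$ we have
\begin{align}\label{eq:Frob}
  \Hom_\g(F^*,\cF(M,M'))=\Hom_\g(M,F\otimes M').
\end{align}
An {\it anti-isomorphism} of bimodules is a linear bijection that interchanges the left and right actions through the antipode of $U(\g)$.

Let $\cW$ be the algebra of algebraic differential operators on the big cell $N^-\subset G/P$. The $\h$-finite dual of $M_\p(\lambda)$ is $\C[N^-]$, on which $\g$ acts by first order operators $\pi_\lambda(Z)\in\cW$. This is the action on sections of $\cL_\lambda$, the half-density bundle twisted by the character $-\lambda$. Let $\cW(\lambda,\mu)$ be the space of those $d\in\cW$ which are finite under $d\mapsto\pi_\mu(Z)d-d\pi_\lambda(Z)$. The first part of the following lemma is the usual duality between homomorphisms and differential operators, cf. \cite{CS}.

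\begin{lem}\label{Adjoint}
Transposition is an anti-isomorphism from $\cF(M_\p(\mu),M_\p(\lambda))$ onto $\cW(\lambda,\mu)$. Moreover, there are anti-isomorphisms
\begin{align*}
  \dagger:\cF(M_\p(\mu),M_\p(\lambda))\to\cF(M_\p(-\lambda),M_\p(-\mu))
\end{align*}
which reverse compositions.
\end{lem}
\begin{proof}
The transpose of a homomorphism $M_\p(\mu)\to F\otimes M_\p(\lambda)$ is an $N^-$-equivariant map $F^*\otimes\C[N^-]\to\C[N^-]$, whose value at the base point depends on a finite jet only. It is therefore a differential operator with polynomial coefficients. Conversely, every element of $\cW$ is a finite sum of $\h$-weight vectors, and so has a transpose. Together with \eqref{eq:Frob} this proves the first claim. The formal adjoint with respect to the Haar measure of $N^-$ takes $\pi_\lambda(Z)$ to $-\pi_{-\lambda}(Z)$. Hence it maps $\cW(\lambda,\mu)$ onto $\cW(-\mu,-\lambda)$, and this defines $\dagger$.
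\end{proof}

We shall use the following simple fact twice.
\begin{enumerate}
\item[($*$)] Let a rational section of a $G$-equivariant vector bundle on a smooth $G$-variety have a pole along a prime divisor which is not $G$-stable. Then some $Z\in\g$ increases the order of this pole.
\end{enumerate}
Indeed, it suffices to take $Z$ generically transversal to the divisor. By ($*$), the elements of $\cW(\lambda,\lambda)$ have no poles on $G/P$. So $A_\lambda\st\cW(\lambda,\lambda)$ is the algebra of global twisted differential operators on $\cL_\lambda$.

Let $X\st T^*(G/P)=G\times_P\n$. Its points are the pairs consisting of a conjugate of $\p$ and an element of the nilradical of this conjugate. The moment map $X\to\g$ is projective and generically finite over $\overline{\mathbb{O}}$, and the preimage of $\mathbb{O}$ is a single dense $G$-orbit. Thus $\C[X]$ is a finite $S(\g)$-module, and $X\to\Spec\C[X]$ is projective and birational. The canonical bundle of $X$ is trivial, so $H^1(X,\cO_X)=0$ by the Grauert-Riemenschneider theorem. Therefore the principal symbol gives an isomorphism, cf. \cite{BB},
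\begin{align}\label{eq:gr}
  \gr A_\lambda=\C[X].
\end{align}

\section{Knapp-Stein conjugation for a maximal parabolic subalgebra}\label{Conj}

In this section $\g$ is simple and $\p$ is maximal, with opposite $\p^-$. We drop the index $\alpha$ from $\omega_\alpha$, $f_\alpha$ and $k_\alpha$, and we write $t$ for the parameter $t\omega$. Put
\begin{align*}
  M(t)\st M_\p(t\omega),\qquad M^-(t)\st M_{\p^-}(t\omega),
\end{align*}
and let $L(t)$, $L^-(t)$ be the socles of these modules. We abbreviate
\begin{align*}
  \cB(s,t)\st\cF(M(s),M(t)),\qquad \cH(s,t)\st\cF(L(s),L(t)),
\end{align*}
and define $\cB^-(s,t)$ and $\cH^-(s,t)$ in the same way for $\p^-$.

\subsection{The socle in codimension one}
The symbols of the elements of $L(t)$ span a non-zero $P$-stable ideal $\gr L(t)\subset\C[\n]$. Its greatest common divisor is a semi-invariant, whose weight we denote by $-\delta(t)\omega$. If $f$ does not exist, then $\delta(t)=0$ for all $t$. Otherwise $\delta(t)\in k\N_0$. We have $\delta(t)=0$ if and only if $M(t)/L(t)$ is zero or has dimension at most $\dim\n-2$.

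\begin{lem}\label{Casimir}
If $M(t)$ is reducible, then $t$ is real and positive, and $\delta(t)\leq2t$.
\end{lem}
\begin{proof}
The highest weight of $L(t)$ has the form $(t-a)\omega-\rho_\n+\nu$, where $a>0$, and $\nu$ is orthogonal to $\omega$ and dominant integral for $\fl$. Comparing the eigenvalues of the Casimir element on $L(t)$ and $M(t)$, we find
\begin{align*}
  a(a-2t)(\omega,\omega)=(\rho_\fl,\rho_\fl)-(\nu+\rho_\fl,\nu+\rho_\fl)\leq0 .
\end{align*}
So $t$ is real and $a\leq2t$. The symbol of the highest weight vector is divisible by the greatest common divisor of $\gr L(t)$, whence $\delta(t)\leq a$.
\end{proof}

\begin{lem}\label{Extension}
Restriction to the socle is an injective bimodule map $\cB(s,t)\to\cH(s,t)$. It is bijective if $\delta(s)=0$.
\end{lem}
\begin{proof}
By \eqref{eq:Frob} it suffices to consider homomorphisms $u:M(s)\to F\otimes M(t)$. The module $F\otimes(M(t)/L(t))$ has smaller dimension than the simple module $L(s)$, so $u$ maps $L(s)$ into $F\otimes L(t)$. Put $C\st M(s)/L(s)$. Since $F\otimes M(t)$ is free over $U(\n^-)$, there is no non-zero $U(\n^-)$-linear map $C\to F\otimes M(t)$. This gives the injectivity.

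Now let $\delta(s)=0$. Then $\gr C$ is supported in codimension at least two, so $\Ext^1_{\C[\n]}(\gr C,\C[\n])=0$. It follows that $\Ext^1_{U(\n^-)}(C,U(\n^-))=0$, because the associated graded of the latter group is a subquotient of the former \cite[Chapter 2]{Bj}. Hence a homomorphism $L(s)\to F\otimes M(t)$ extends to a $U(\n^-)$-linear map $u$ on $M(s)$.

It remains to see that $u$ commutes with $\g$. Let $\g=\bigoplus\g_j$ be the grading with $\n^-=\bigoplus_{j<0}\g_j$. Let $Z\in\g_j$, $j\geq0$, and assume that $u$ commutes with $\g_i$ for all $i<j$. For $Y\in\n^-$ we get $[Y,[Z,u]]=[[Y,Z],u]=0$. So $[Z,u]$ is $U(\n^-)$-linear. It vanishes on $L(s)$, and is therefore zero.
\end{proof}

\subsection{The conjugation and Bernstein-Sato operators}
Twisting by the Chevalley involution takes $M(t)$ to $M^-(-t)$, and it takes a simple highest weight module to its $\h$-finite dual. Thus the dual of $L(t)$ is isomorphic to $L^-(-t)$. We fix such isomorphisms. Transposition then gives anti-isomorphisms
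\begin{align*}
  *:\cH(s,t)\to\cH^-(-t,-s),
\end{align*}
which reverse compositions. Also, Lemma \ref{Extension} for $\p^-$ says that $\cB^-(s,t)=\cH^-(s,t)$ whenever $\delta(-s)=0$.

\begin{theorem}\label{Conjugation}
If $\delta(t)=0$ or $\delta(-s)=0$, then there is an injective bimodule map
\begin{align*}
  \cB(s,t)\to\cB^-(s,t).
\end{align*}
For $s=t>0$ it is an isomorphism of algebras.
\end{theorem}
\begin{proof}
If $\delta(-s)=0$, we take the composition
\begin{align*}
  \cB(s,t)\xrightarrow{\ \dagger\ }\cB(-t,-s)\hookrightarrow\cH(-t,-s)\xrightarrow{\ *\ }\cH^-(s,t)=\cB^-(s,t).
\end{align*}
Otherwise $\delta(t)=0$, and we take
\begin{align*}
  \cB(s,t)\hookrightarrow\cH(s,t)\xrightarrow{\ *\ }\cH^-(-t,-s)=\cB^-(-t,-s)\xrightarrow{\ \dagger\ }\cB^-(s,t).
\end{align*}
Each of them involves two anti-isomorphisms. If $s=t>0$, then $M(-t)$ is simple by Lemma \ref{Casimir}. So the first composition applies, and its middle arrow is an equality.
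\end{proof}

\begin{remark}
For generic $t$, the duality between $M(t)$ and $M^-(-t)$ is the Shapovalov form, which is the algebraic counterpart of the Knapp-Stein operator. This explains our terminology. The multiplication by a section of the ample generator $\cO(1)$ on $G/P$ maps $\cL_t$ to $\cL_{t+1}$, and so defines an element of $\cB(t+1,t)$. By Lemma \ref{Casimir}, the numbers $\delta(t)$ and $\delta(-t-1)$ are never both positive. The conjugate of a multiplication operator is therefore differential for every $t$. For the quadric and the section $x_n$ this is the statement about the Bernstein-Sato operator \eqref{eq:FOS}.
\end{remark}

\subsection{Construction of invariant operators}
Assume now that $f$ exists. It defines a $G$-invariant section of the pull-back of $\cO(-k)$ to $X$, with zero set the prime divisor
\begin{align*}
  X_f\st G\times_P\{f=0\}.
\end{align*}
This is the only $G$-stable prime divisor in $X$. Since $X$ is closed in $G/P\times\g$, the bundle $\cO(1)$ is ample relative to the moment map, and so is $\cO_X(-X_f)=\cO(k)$.

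The next lemma is an instance of the Weyl group symmetry of quantized symplectic resolutions, see Namikawa \cite{N} and Losev \cite{Lo}. We deduce it from Theorem \ref{Conjugation}.

\begin{lem}\label{Iota}
Let $f$ exist, and let $t>0$. Then $\p^-$ is conjugate to $\p$. There is an algebra isomorphism $\iota:A_t\to A_{-t}$ which preserves orders and principal symbols, and satisfies $\iota(\pi_t(Z))=\pi_{-t}(Z)$ for $Z\in\g$.
\end{lem}
\begin{proof}
Let $A^-_t$ and $X^-$ be the analogues of $A_t$ and $X$ for $\p^-$. Theorem \ref{Conjugation} and Lemma \ref{Adjoint} give an algebra isomorphism $\Phi:A_t\to A_t^-$ which is compatible with the maps from $U(\g)$. By \eqref{eq:gr}, both order filtrations are good filtrations of $U(\g)$-modules. Hence $\ord\Phi(a)-\ord a$ is bounded. Both graded algebras are domains, so replacing $a$ by its powers shows that $\ord\Phi(a)=\ord a$. We obtain a graded, $G$-equivariant isomorphism $\gr\Phi:\C[X]\to\C[X^-]$ over $S(\g)$.

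It defines a birational map $\vartheta:X\dashrightarrow X^-$ over $\Spec\C[X]$. Both varieties are smooth, projective over this base, and have trivial canonical bundle. So $\vartheta$ is an isomorphism in codimension one \cite[\S3.8]{KM}. The strict transform $X_f^-$ of $X_f$ is a $G$-stable prime divisor. It is therefore defined by a semi-invariant on $\n^-$, and $-X^-_f$ is relatively ample. Consequently $\vartheta$ is an isomorphism,
\begin{align*}
  X=\Proj\bigoplus_{j\geq0}\Gamma(X,\cO(-jX_f))\simeq\Proj\bigoplus_{j\geq0}\Gamma(X^-,\cO(-jX^-_f))=X^- .
\end{align*}
It commutes with $G$, with the dilations and with the moment maps. On the zero sections it gives an equivariant isomorphism $G/P\to G/P^-$. Thus $\p^-$ is conjugate to $\p$, and this isomorphism is the identity of the variety of conjugates of $\p$. As $\vartheta$ commutes with dilations, it is compatible with the projections to this variety. So $\vartheta$ fixes both entries of a point of $X=X^-$, that is, $\vartheta$ is the identity.

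An element conjugating $\p$ to $\p^-$ can be chosen to normalize $\fl$, and it then sends $\omega$ to $-\omega$. Hence $A_t^-=A_{-t}$, and we take $\iota\st\Phi$.
\end{proof}

\begin{example}
For the quadric, $f(\xi)=\xi_1^2+\dots+\xi_n^2$ and $k=2$. The operator $\Delta^m$ intertwines $\pi_m$ with $\pi_{-m}$, and its symbol is $f^m$.
\end{example}

We now show that this pattern is general.

\begin{theorem}\label{Existence}
Let $f$ exist, and let $t=mk/2$ with $m\in\N$. Then $M(-t)$ embeds into $M(t)$. Its image is $L(t)$, and $\delta(t)=2t$.
\end{theorem}
\begin{proof}
We construct $d\in\cW$ with principal symbol $f^m$ such that $\pi_{-t}(Z)d=d\pi_t(Z)$ for all $Z\in\g$. Its transpose is the required embedding. The remaining claims then follow, since $M(-t)$ is simple.

Symbols of operators from $\cL_t$ to $\cL_{-t}$ are sections of $\cO(-mk)$ over $T^*N^-$, which we trivialize by means of $N^-$. For $a\in A_t$ and $d\in\cW$ put
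\begin{align*}
  E_a(d)\st\iota(a)d-da .
\end{align*}
Direct calculation gives
\begin{align}\label{eq:E}
  E_{ab}(d)=\iota(a)E_b(d)+E_a(d)b,\qquad E_{[a,b]}=E_aE_b-E_bE_a .
\end{align}
Let $\bar a$ and $\bar d$ be the principal symbols. By Lemma \ref{Iota}, $E_a(d)$ has order at most $\ord a+\ord d-1$. Its symbol in this order is
\begin{align*}
  \nabla_{\bar a}\bar d\st\{\bar a,\bar d\}+\kappa(\bar a)\bar d,
\end{align*}
where $\kappa(\bar a)$ is the symbol of $\iota(a)-a$ in order $\ord a-1$. This expression is a derivation in $\bar a\in\C[X]$. For $Z\in\g$, the operator $\nabla_Z$ is the action of $Z$ on sections of $\cO(-mk)$, so $\nabla_Zf^m=0$. As $\C[X]$ is algebraic over the subalgebra generated by $\g$, we get $\nabla_{\bar a}f^m=0$ for all $\bar a$. Hence
\begin{align}\label{eq:nabla}
  \nabla_{\bar a}(f^mg)=f^m\{\bar a,g\}\qquad\text{for every rational function $g$ on $X$.}
\end{align}

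Let $r\st\deg f^m$. We show by induction on $i\geq2$ that there is $d$ with principal symbol $f^m$ and
\begin{align}\label{eq:ind}
  \ord E_a(d)\leq r+\ord a-i\qquad\text{for all }a\in A_t .
\end{align}
For $i=r+2$ this gives $E_{\pi_t(Z)}(d)=0$, as desired. For $i=2$, any $d$ with principal symbol $f^m$ will do.

Assume \eqref{eq:ind}, and write the symbol of $E_a(d)$ in order $r+\ord a-i$ as $f^m\xi(\bar a)$. It depends only on $\bar a$. By \eqref{eq:E} and \eqref{eq:nabla}, $\xi$ is a derivation both of the product and of the Poisson bracket. So $\xi$ is a rational symplectic vector field on $X$, homogeneous of degree $-i$. The symplectic form has degree one. Its contraction with $\xi$ is thus a closed $1$-form of degree $1-i\neq0$, which is exact by Cartan's formula for the Euler field. We obtain a rational section $w$ of $\cO(-mk)$, homogeneous of degree $r+1-i$, with
\begin{align*}
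  \nabla_{\bar a}w=f^m\xi(\bar a)\qquad\text{for all }\bar a\in\C[X].
\end{align*}
In particular, $\nabla_Zw$ is regular on $T^*N^-$ for all $Z\in\g$.

We claim that $w$ itself is regular on $T^*N^-$. By ($*$), the only possible pole is along $X_f$. Suppose that it has order $j\geq1$. Then $f^jw$ restricts to a non-zero regular section of $\cO(-(m+j)k)$ on $X_f\cap T^*N^-$. This section is $\g$-invariant, because $\nabla_Z(f^jw)=f^j\nabla_Zw$ vanishes on $X_f$; here $\nabla_Z$ on the left denotes the action on $\cO(-(m+j)k)$. It is therefore $G$-invariant as a rational section, and so regular on all of $X_f$. The moment map sends $X_f$ into $\overline{\mathbb{O}}\setminus\mathbb{O}$, which has dimension at most $\dim X-2$. Hence every point of $X_f$ lies on a complete curve in $X_f$ that is contracted by the moment map. The bundle $\cO(-(m+j)k)$ has negative degree on such a curve, so the section vanishes. This contradiction proves the claim.

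Thus $w$ is the symbol of an element of $\cW$ of order $r+1-i<r$, or zero. Subtracting this element from $d$ gives \eqref{eq:ind} with $i+1$ in place of $i$.
\end{proof}

\subsection{The exceptional parameters}
We turn to the converse of Theorem \ref{Existence}. The polynomiality argument in the proof is the one behind Joseph's Goldie rank polynomials \cite{J}.

\begin{theorem}\label{Exceptional}
The following conditions on $t\in\C$ are equivalent:
\begin{enumerate}
\item $\delta(t)>0$;
\item $f$ exists and $2t/k\in\N$;
\item $t\neq0$ and $M(-t)$ embeds into $M(t)$.
\end{enumerate}
Moreover, if $f$ exists, then $k\in\{1,2\}$.
\end{theorem}
\begin{proof}
By Theorem \ref{Existence}, (2) implies (1) and (3). By Lemma \ref{Basic}, (3) implies (2). Assume (1). Then $f$ exists, and $t>0$ by Lemma \ref{Casimir}. We shall show that $k\in\{1,2\}$ and $2t\in k\Z$. This also proves the last claim, since (1) holds for $t=k/2$ whenever $f$ exists.

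We first use the multiplication operators to shift $t$. Let $F$ be the simple module of highest weight $\omega$, with highest weight vector $e$, and let $v_s$ be the generator of $M(s)$. There is a homomorphism $M(s+1)\to M(s)\otimes F$ with $v_{s+1}\mapsto v_s\otimes e$. As in Lemma \ref{Extension}, it maps $L(s+1)$ into $L(s)\otimes F$. Composing it with the $\n^-$-invariant functional on $F$ that has value $1$ on $e$ gives the identity map of $U(\n^-)$. So $L(s+1)\subset L(s)$ as left ideals of $U(\n^-)$, and $\delta(s+1)\geq\delta(s)$. Therefore $\delta(s)>0$ for all $s\in t+\N_0$.

From now on let $s\in t+\N_0$ be so large that $\lambda_s\st\rho_\fl+s\omega$ is dominant and regular. Let $W$ and $W_\fl$ be the Weyl groups of $\g$ and $\fl$. We use Jantzen's translation functors \cite[Chapter 7]{H}. They are exact, and take the Verma module with parameter $w\lambda$, for $w$ in the integral Weyl group, to the one with parameter $w\lambda'$, provided that $\lambda$ is dominant regular and $\lambda'$ is dominant with $\lambda'-\lambda$ integral. They are equivalences if $\lambda'$ is regular too. In particular, translation from $\lambda_s$ to $\lambda_{s+1}$ takes $M(s)$ to $M(s+1)$, and hence $L(s)$ to $L(s+1)$. So there are integers $c_w$, independent of $s$, with
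\begin{align}\label{eq:char}
  \ch\big(M(s)/L(s)\big)\prod_{\gamma>0}(e^{\gamma/2}-e^{-\gamma/2})=\sum_{w\in W}c_we^{w\lambda_s}.
\end{align}
Let $\sigma\in W_\fl$ be a simple reflection. Subtracting the corresponding fundamental weight from $\lambda_s$ gives a dominant weight with stabilizer $\{1,\sigma\}$. Translation to this weight annihilates $M(s)$, as one sees from its character, and so it annihilates $M(s)/L(s)$. This means that $c_{w\sigma}=-c_w$.

Now evaluate \eqref{eq:char} at $h\in\h$ and expand at $h=0$. Let $\varpi$ be the product of the positive roots of $\fl$, and put $b\st\deg\varpi+1$. The term of degree $b$ on the right is $Q(\lambda_s,h)$, where
\begin{align*}
  Q(\lambda,h)\st\frac1{b!}\sum_{w\in W}c_w(w\lambda)(h)^b .
\end{align*}
As a polynomial in $\lambda$, this is homogeneous of degree $b$ and antisymmetric under $W_\fl$. It is thus the product of the positive coroots of $\fl$ and a $W_\fl$-invariant linear form. Hence $Q(\lambda_s,h)=s\,Q_1(h)$, with $Q_1$ independent of $s$.

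The left-hand side of \eqref{eq:char} equals
\begin{align*}
  e^{s\omega}K_s\prod_{\gamma>0,\ \gamma\text{ a root of }\fl}(e^{\gamma/2}-e^{-\gamma/2}),
\end{align*}
where $K_s$ is the numerator of the $\h$-graded Hilbert series of $\C[\n]/\gr L(s)$. For a module supported in codimension at least two, this numerator vanishes to second order at $h=0$, see \cite[Chapter 8]{MS}. Dividing $\gr L(s)$ by its greatest common divisor, we get
\begin{align*}
  K_s(h)=1-e^{-\delta(s)\omega(h)}+O(h^2)=\delta(s)\omega(h)+O(h^2).
\end{align*}
So the term of degree $b$ on the left is $\delta(s)\omega(h)\varpi(h)$.

We conclude that $\delta(s)=cs$ for all large $s\in t+\N_0$, with a constant $c>0$. Now $c=\delta(s+1)-\delta(s)$ lies in $k\Z$, and $c\leq2$ by Lemma \ref{Casimir}. Thus $c\in\{1,2\}$ and $k$ divides $c$. Finally, $2s=(2/c)\delta(s)\in k\Z$. Since $k$ divides $2$, also $2t\in k\Z$.
\end{proof}

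The equivalence of (2) and (3) is a uniform version of the classification in \cite{M1}. What we need below is the equivalence with (1), which identifies the parameters excluded in Theorem \ref{Conjugation}. At these parameters we have the following substitute.

\begin{corollary}\label{Split}
If $\delta(t)>0$ and $\delta(-s)>0$, then the bimodules $\cB(s,t)$ and $\cB(-s,t)$ are isomorphic.
\end{corollary}
\begin{proof}
By Theorems \ref{Exceptional} and \ref{Existence} we have $L(-s)\simeq M(s)$. The module $M(-t)$ is simple by Lemma \ref{Casimir}. So Lemma \ref{Extension} gives
\begin{align*}
  \cB(-t,-s)=\cH(-t,-s)\simeq\cB(-t,s).
\end{align*}
Now apply $\dagger$ to both sides.
\end{proof}

\section{Applications to scalar generalized Verma modules}\label{Appl}

We return to an arbitrary semisimple $\g$ and an arbitrary $\p$, and abbreviate
\begin{align*}
  \Hom_\p(\mu,\lambda)\st\Hom_\g(M_\p(\mu),M_\p(\lambda)).
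\end{align*}
The results of Section \ref{Conj} apply to the unique simple ideal of $\m_\alpha$ that is not contained in $\fl$. The complementary ideal acts on the scalar generalized Verma modules of $\m_\alpha$ by a character. This character does not change if $\p_\alpha$ is replaced by $\p_{-\alpha}$, or $\lambda$ by $s_\alpha\lambda$.

\subsection{Crossing a wall}
Call a pair $(\mu,\lambda)$ {\it exceptional} for $\alpha\in\Sigma$ if $f_\alpha$ exists and
\begin{align*}
  \langle\lambda,\beta_\alpha^\vee\rangle\in\N,\qquad\langle\mu,\beta_\alpha^\vee\rangle\in-\N .
\end{align*}

\begin{prop}\label{Wall}
Let $\alpha$ be simple for $\p$, and let $\p'$ be adjacent to $\p$ along $\alpha$. Assume that $\Hom_\p(\mu,\lambda)\neq0$.
\begin{enumerate}
\item If $(\mu,\lambda)$ is not exceptional for $\alpha$, then $\Hom_{\p'}(\mu,\lambda)\neq0$.
\item If $(\mu,\lambda)$ is exceptional for $\alpha$, then $\Hom_\p(s_\alpha\mu,\lambda)\neq0$.
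\end{enumerate}
\end{prop}
\begin{proof}
Write $\q=\m_\alpha\oplus\fu$, and let $V(\lambda)$ be the $\m_\alpha$-module $M_{\p_\alpha}(\lambda-\rho_\fu)$, with $\fu$ acting by zero. Then
\begin{align*}
  M_\p(\lambda)=U(\g)\otimes_{U(\q)}V(\lambda)=U(\fu^-)\otimes V(\lambda),
\end{align*}
and $\Hom_\p(\mu,\lambda)$ is the space of $\q$-homomorphisms from $V(\mu)$ to this module. The center of $\m_\alpha$ has finite-dimensional weight spaces in $U(\fu^-)$. So such a homomorphism takes values in $F\otimes V(\lambda)$ for a finite-dimensional $\m_\alpha$-submodule $F\subset U(\fu^-)$. By \eqref{eq:Frob} it belongs to $F\otimes\cB$, where $\cB\st\cF(V(\mu),V(\lambda))$ is formed with respect to $\m_\alpha$. Therefore
\begin{align}\label{eq:functor}
  \Hom_\p(\mu,\lambda)=\{w\in U(\g)\otimes_{U(\q)}\cB:\ Zw=wZ\text{ for all }Z\in\q\}.
\end{align}
The right-hand side depends only on $\q$ and on the $U(\m_\alpha)$-bimodule $\cB$. It takes injective bimodule maps to injective maps, since $U(\g)$ is free over $U(\q)$. The same formula holds for $\p'$, with $\p_{-\alpha}$ in place of $\p_\alpha$.

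Put $s\st t_\alpha(\mu)$ and $t\st t_\alpha(\lambda)$, and note that $t_\alpha(\rho_\fu)=0$. By Theorem \ref{Exceptional}, the pair $(\mu,\lambda)$ is exceptional precisely when $\delta(t)>0$ and $\delta(-s)>0$. So (1) follows from Theorem \ref{Conjugation}, and (2) follows from Corollary \ref{Split}.
\end{proof}

\subsection{The root system and the elementary homomorphisms}

\begin{lem}\label{RootSystem}
The set $R$ is a reduced crystallographic root system in its linear span. If $\alpha$ is simple for $\p$ and $f_\alpha$ exists, then $s_\alpha$ permutes $R_\p^+\setminus\{\beta_\alpha\}$.
\end{lem}
\begin{proof}
Let $\beta_\alpha,\beta_\gamma\in R$. By Lemma \ref{Iota}, some element of the connected subgroup with Lie algebra $\m_\alpha$ normalizes $\fl$ and conjugates $\p_\alpha$ to $\p_{-\alpha}$. It acts on $\fa^*$ as $s_\alpha$ and conjugates $\p_\gamma$ to $\p_{s_\alpha\gamma}$. Hence $s_\alpha\beta_\gamma\in R$. If $\alpha$ is simple for $\p$, this element normalizes $\fu$, which gives the last claim. Since $\beta_\gamma$ is a sum of roots and $k_\alpha$ divides $2$, the number $\langle\beta_\gamma,\beta_\alpha^\vee\rangle=2t_\alpha(\beta_\gamma)/k_\alpha$ is an integer. Finally, $R$ has at most one element on each ray, and $R=-R$.
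\end{proof}

Let $\alpha\in\Sigma(\p)$ and $t_\alpha(\lambda)\neq 0$. By Theorem \ref{Exceptional}, the $\m_\alpha$-module $M_{\p_\alpha}(s_\alpha\lambda)$ embeds into $M_{\p_\alpha}(\lambda)$ if and only if $f_\alpha$ exists and $\langle\lambda,\beta_\alpha^\vee\rangle\in\N$. In this situation Matumoto \cite{M1} constructed a homomorphism for $\g$, which is called elementary. We include a short proof of its existence.

\begin{prop}\label{Elementary}
If $\beta_\alpha\in R_\p^+$ and $m\st\langle\lambda,\beta_\alpha^\vee\rangle\in\N$, then $\Hom_\p(s_\alpha\lambda,\lambda)\neq0$.
\end{prop}
\begin{proof}
Fix $m$, and let $\lambda$ vary in the hyperplane $\langle\lambda,\beta_\alpha^\vee\rangle=m$. A homomorphism is a solution of a homogeneous linear system in the weight space of $U(\n^-)$ of weight $-m\beta_\alpha$. This space is finite-dimensional, and the coefficients of the system are polynomial in $\lambda$. So the existence of a non-zero solution is a closed condition, and we may assume that $t_\gamma(\lambda)\notin\R$ for all $\gamma\in\Sigma\setminus\{\pm\alpha\}$.

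Choose $\p_1$ such that $\alpha\in\Sigma(\p_1)$ is simple. Inducing the embedding of Theorem \ref{Existence} shows that $\Hom_{\p_1}(s_\alpha\lambda,\lambda)\neq0$. The chambers of $\p_1$ and $\p$ lie on the same side of $\ker\alpha$. They are thus joined by a gallery which crosses only hyperplanes $\ker\gamma$ with $\gamma\neq\pm\alpha$. The pair $(s_\alpha\lambda,\lambda)$ is not exceptional for any such $\gamma$, so Proposition \ref{Wall}(1) applies at each step.
\end{proof}

\subsection{The classification}
We write $\mu\preceq_\p\lambda$ if there is a chain \eqref{eq:chain} from $\lambda$ to $\mu$. All members of a chain are congruent modulo $\Z R$. The following lemma is a form of the lifting property of the Bruhat order, cf. \cite{D}.

\begin{lem}\label{Lifting}
Let $\alpha$ be simple for $\p$, and let $\p'$ be adjacent to $\p$ along $\alpha$. Assume that $\mu\preceq_{\p'}\lambda$, that $t_\alpha(\lambda-\mu)>0$, and that $(\mu,\lambda)$ is not exceptional for $\alpha$. Then $\mu\preceq_\p\lambda$.
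\end{lem}
\begin{proof}
The only root in $R^+_{\p'}$ that can fail to lie in $R_\p^+$ is $-\beta_\alpha$. We may thus assume that $f_\alpha$ exists and that $-\beta_\alpha$ occurs in a given $\p'$-chain from $\lambda$ to $\mu$. By Lemma \ref{RootSystem}, the number $m(\nu)\st\langle\nu,\beta_\alpha^\vee\rangle$ is then an integer for every member $\nu$ of the chain. Let $\nu^+$ and $\nu^-$ be the elements of $\{\nu,s_\alpha\nu\}$ with $m(\nu^+)\geq0\geq m(\nu^-)$. We have $\nu^-\preceq_\p\nu^+$.

Consider one step of the chain, from $\nu_1$ down to $\nu_2$. We claim that $\nu_2^\pm\preceq_\p\nu_1^\pm$. If the step uses $-\beta_\alpha$, then $\nu_2^\pm=\nu_1^\pm$. Otherwise it uses a root in $R_\p^+\setminus\{\beta_\alpha\}$, and Lemma \ref{RootSystem} gives
\begin{align*}
  \nu_2\preceq_\p\nu_1\qquad\text{and}\qquad s_\alpha\nu_2\preceq_\p s_\alpha\nu_1 .
\end{align*}
One of these two relations has $\nu_2^+$ on the left, and its right-hand side is $\preceq_\p\nu_1^+$. One of them has $\nu_1^-$ on the right, and its left-hand side is $\succeq_\p\nu_2^-$. This proves the claim.

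It follows that $\mu^+\preceq_\p\lambda^+$ and $\mu^-\preceq_\p\lambda^-$. The assumptions say that either $m(\lambda)>m(\mu)\geq0$ or $0\geq m(\lambda)>m(\mu)$. So $(\mu,\lambda)$ equals $(\mu^+,\lambda^+)$ or $(\mu^-,\lambda^-)$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{Main}
Let $\g$ be a complex semisimple Lie algebra, $\p$ a parabolic subalgebra, and $\lambda,\mu\in\fa^*$. Then
\begin{align*}
  \Hom_\g(M_\p(\mu),M_\p(\lambda))\neq0\quad\Longleftrightarrow\quad\mu\preceq_\p\lambda .
\end{align*}
In this case the space is spanned by the composition of the elementary homomorphisms along any chain \eqref{eq:chain}. In particular, Matumoto's conjecture is true.
\end{theorem}
\begin{proof}
If $\mu\preceq_\p\lambda$, then the homomorphisms of Proposition \ref{Elementary} along a chain are injective. So their composition is non-zero, and it spans the space by Lemma \ref{Basic}.

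Conversely, let $\Hom_\p(\mu,\lambda)\neq0$ and put $\eta\st\lambda-\mu$. This is a sum of roots of $\n$. We prove $\mu\preceq_\p\lambda$ for all $\p$ with Levi factor $\fl$ simultaneously, by induction on the lexicographically ordered pair
\begin{align*}
  \Big((\eta,\eta),\ \#\{\gamma\in\Sigma(\p):(\eta,\gamma)>0\}\Big).
\end{align*}
The first entry ranges over a discrete subset of $\R_{\geq0}$, since $\eta$ lies in the root lattice.

For $\eta=0$ there is nothing to prove. Otherwise $(\eta,\eta)>0$, and $\eta$ is a non-negative combination of simple elements of $\Sigma(\p)$. So there is a simple $\alpha\in\Sigma(\p)$ with $t_\alpha(\eta)>0$.

Suppose first that $(\mu,\lambda)$ is exceptional for $\alpha$. Then $\Hom_\p(s_\alpha\mu,\lambda)\neq0$ by Proposition \ref{Wall}(2). The vectors $\lambda-s_\alpha\mu$ and $\eta$ have the same component orthogonal to $\omega_\alpha$, and
\begin{align*}
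  |t_\alpha(\lambda-s_\alpha\mu)|=|t_\alpha(\lambda)+t_\alpha(\mu)|<t_\alpha(\lambda)-t_\alpha(\mu)=t_\alpha(\eta).
\end{align*}
So the first entry of the pair has decreased, and $s_\alpha\mu\preceq_\p\lambda$ by induction. Since $\langle s_\alpha\mu,\beta_\alpha^\vee\rangle\in\N$, we also have $\mu\preceq_\p s_\alpha\mu$.

Suppose now that $(\mu,\lambda)$ is not exceptional for $\alpha$, and let $\p'$ be adjacent to $\p$ along $\alpha$. Then $\Hom_{\p'}(\mu,\lambda)\neq0$ by Proposition \ref{Wall}(1). The first entry of the pair is unchanged and the second has dropped by one. So $\mu\preceq_{\p'}\lambda$ by induction, and Lemma \ref{Lifting} gives $\mu\preceq_\p\lambda$.
\end{proof}

\subsection{Examples and real flag manifolds}
The root system $R$ depends only on data for maximal parabolic subalgebras. These can be found directly from the semi-invariants or, by Theorem \ref{Exceptional}, read off from the results of \cite{M1}. So the criterion is explicit in all types.

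\begin{example}
If $\fl=\h$, then $f_\alpha$ is linear and $\beta_\alpha=\alpha$. We recover the theorem of \cite{V,BGG}.

Let $\g=\mathfrak{sl}(n,\C)$, and let $\fl$ have diagonal blocks of sizes $a_1,\dots,a_r$, with traces $\varepsilon_1,\dots,\varepsilon_r$. Each $\n_\alpha$ is a space of $a_i\times a_j$ matrices. It has a non-constant semi-invariant exactly when $a_i=a_j$, namely the determinant. Thus $R=\{\varepsilon_i-\varepsilon_j:i\neq j,\ a_i=a_j\}$, and we recover the theorem of \cite{M3}.
\end{example}

\begin{example}
Let $\g=\mathfrak{sp}(2n,\C)$ and $\fl=\mathfrak{gl}(a_1)\oplus\dots\oplus\mathfrak{gl}(a_r)$, where $a_1+\dots+a_r=n$. Besides spaces of $a_i\times a_j$ matrices, the $\n_\alpha$ include the symmetric $a_i\times a_i$ matrices, whose determinant has weight $\pm2\varepsilon_i$. Hence
\begin{align*}
  R=\{\pm\varepsilon_i\pm\varepsilon_j:i\neq j,\ a_i=a_j\}\cup\{\pm2\varepsilon_i\}.
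\end{align*}
For $\lambda=\sum\lambda_i\varepsilon_i$, the numbers $\langle\lambda,\beta^\vee\rangle$ are $\pm\lambda_i\pm\lambda_j$ and $\pm\lambda_i$. Let $r_a$ be the number of blocks of size $a$. Then, for all regular or singular parameters, the modules $M_\p(\lambda)$ embed into each other in the same way as the Verma modules of $\bigoplus_a\mathfrak{sp}(2r_a,\C)$.
\end{example}

Finally, let $G_\R$ be a real form of $G$ such that $P$ is defined over $\R$. For a character $\chi$ of $P_\R$, let $\mathcal{E}_\chi$ be the associated line bundle on $G_\R/P_\R$, and put $\lambda_\chi\st\rho_\n-d\chi$.

\begin{corollary}
A non-zero $G_\R$-invariant differential operator from $\mathcal{E}_{\chi_1}$ to $\mathcal{E}_{\chi_2}$ exists if and only if $\lambda_{\chi_2}\preceq_\p\lambda_{\chi_1}$ and $\chi_2\chi_1^{-1}$ is the restriction of the algebraic character of $P$ with differential $\lambda_{\chi_1}-\lambda_{\chi_2}$. It is then unique up to a scalar, and it is a composition of operators dual to elementary homomorphisms.
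\end{corollary}
\begin{proof}
By \cite{CS}, these operators correspond to the vectors in $U(\g)\otimes_{U(\p)}\chi_1^{-1}$ on which $P_\R$ acts by $\chi_2^{-1}$. Such a vector defines a homomorphism $M_\p(\lambda_{\chi_2})\to M_\p(\lambda_{\chi_1})$. Conversely, the element of $U(\n^-)$ that defines a homomorphism transforms under the Levi subgroup of $P$ by the algebraic character with differential $\lambda_{\chi_2}-\lambda_{\chi_1}$. Now apply Theorem \ref{Main}.
\end{proof}

\end{document}
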